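\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ba}{\mathbf a}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bB}{\mathbf B}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pow}{\mathrm{pow}}
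\newcommand{\ee}{\mathrm{e}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}
\renewcommand{\epsilon}{\varepsilon}

\title{Restricted analytic functions on Hardy fields and transseries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the valued differential field $\T$ of logarithmic-exponential transseries remains model complete when all restricted analytic functions are added, with or without the constant power map or the exponential function. More generally, for every complete, model complete, power bounded o-minimal theory $T$, the theory of $H_T$-fields has a model companion. If $T$ is the theory of a polynomially bounded expansion $\cR$ of the real field, then every maximal $\cR$-Hardy field is a model of this companion. This gives a transfer theorem for differential equations built from restricted analytic functions and exponentiation.
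\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A \textbf{Hardy field} is a field of germs at $+\infty$ of differentiable real functions that contains the derivative of each of its members. The formal counterpart of Hardy fields is the differential field $\T$ of logarithmic-exponential transseries. Both $\T$ and the Hardy fields containing $\R$ are $H$-fields in the sense of~\cite{AD02}. Aschenbrenner, van den Dries, and van der Hoeven proved that the theory of $H$-fields has a model companion. Its models are the \textbf{closed} $H$-fields, meaning those that are $\omega$-free, newtonian, and Liouville closed. They also proved that $\T$ is closed~\cite{ADH17} and that every maximal Hardy field is closed~\cite{ADH24}.

Kaplan extended these results to the expansion $\T_{\pow}$ of $\T$ by the constant power map $(f,r)\mapsto f^r$ and the constant $\ee$~\cite{Kap24}. More recently he extended them to the expansion $\T_{\exp}$ by the exponential function, and to its further expansion by restricted sine and cosine~\cite{Kap26}; see also~\cite[Chapter~8]{Kap21}. To our knowledge, the last of these is the richest expansion of $\T$ previously known to be model complete. All the functions involved satisfy algebraic differential equations, so the equations that have to be solved remain within the reach of~\cite{ADH17}. This fails for a general restricted analytic function.

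Let $\R_{\an}$ be the real field with all restricted analytic functions. These functions extend to $\T$ by Taylor expansion~\cite{DMM97,DMM01}, and we write $\T_{\an}$ for the resulting expansion of the ordered valued differential field $\T$. Let $\T_{\an,\pow}$ and $\T_{\an,\exp}$ be its expansions by the constant power map and $\ee$, and by $\exp$, respectively. Kaplan conjectured in~\cite{Kap23} that $\T_{\an}$ and $\T_{\an,\exp}$ are model complete. We prove this conjecture. For an o-minimal expansion $\cR$ of the real field, an \textbf{$\cR$-Hardy field} is a Hardy field containing $\R$ and closed under all functions definable in $\cR$. It is \textbf{maximal} if no $\cR$-Hardy field properly contains it.

\begin{theoremA}[Corollaries~\ref{cor:transseries} and~\ref{cor:hardy}]\label{thm:A}
The structures $\T_{\an}$, $\T_{\an,\pow}$, and $\T_{\an,\exp}$ are model complete. Every maximal $\R_{\an}$-Hardy field, expanded in the same way, is elementarily equivalent to the corresponding structure.
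\end{theoremA}

The proof does not use convergent power series, and it works for any power bounded o-minimal theory $T$. An \textbf{$H_T$-field} is a model of $T$ with a derivation that obeys the chain rule for definable functions and makes it an $H$-field. Finding a model companion for $H_T$-fields is the long-term goal stated in~\cite{Kap23}. We call an $H_T$-field \textbf{$T$-closed} if it is $\omega$-free, Liouville closed, and \emph{$T$-newtonian}. The last condition is a form of Hensel's lemma for definable differential equations, stated in Section~\ref{sec:newt}.

\begin{theoremA}[Theorems~\ref{thm:main} and~\ref{thm:hardy}]\label{thm:B}
Let $T$ be a complete, model complete, power bounded o-minimal theory of ordered fields. The theory of $T$-closed $H_T$-fields is the model companion of the theory of $H_T$-fields, and it has exactly two completions. If $T=\Th(\cR)$ for an expansion $\cR$ of the real field, then every maximal $\cR$-Hardy field is $T$-closed.
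\end{theoremA}

Theorem~\ref{thm:mainexp} gives the versions with constant powers and with exponentiation. As in~\cite{Kap24,Kap26}, we obtain a transfer theorem and a description of the structure induced on the constants.

\begin{theoremA}[Corollary~\ref{cor:transfer}]
Let $H$ be an $\R_{\an}$-Hardy field closed under logarithms, embedded in $\T_{\an}$ by a map that commutes with $\log$. Then $\T_{\an,\exp}$ and any maximal $\R_{\an}$-Hardy field containing $H$ satisfy the same sentences with parameters from $H$.
\end{theoremA}

\begin{theoremA}[Corollaries~\ref{cor:stable} and~\ref{cor:transseries}]
A subset of $\R^n$ definable with parameters in $\T_{\an}$ is definable in $\R_{\an}$. A subset of $\R^n$ definable with parameters in $\T_{\an,\exp}$ is definable in $\R_{\an,\exp}$.
\end{theoremA}

We do not prove quantifier elimination. The main theorem of~\cite{ADH24} and several results of~\cite{ADH17} are used as input.

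\subsection*{Outline}
Section~\ref{sec:prelim} contains the facts we quote and some estimates for jets. The main problem is to control immediate extensions. In Section~\ref{sec:nests} we assign to each nest of balls an \emph{order}, the least order of a definable differential equation that the nest approximately solves. This follows the treatment of immediate extensions in~\cite[Section~11.4]{ADH17} and~\cite{Kap22}.

Section~\ref{sec:finite} contains the two main new steps. First, a computation with differential forms shows that solving definable differential equations preserves $\omega$-freeness. It plays the role that~\cite[Sections~12.7 and~13.6]{ADH17} play for polynomials. Second, an equation of minimal order is dominated by its linear part near the nest. The polynomial analogue is proved in~\cite[Chapter~14]{ADH17} by unravelling, and we replace unravelling by one application of the eventual equalizer theorem.

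Section~\ref{sec:newt} introduces $T$-newtonianity, which is related to the $T^\partial$-henselianity of Kaplan and Pynn-Coates~\cite{KPC}. In Section~\ref{sec:mc} we prove model completeness, following the plan of~\cite[Chapter~16]{ADH17} and~\cite{Kap24,Kap26}. For the exponential, a compactness argument lets us avoid the approximation results for integrals in~\cite{Kap26}. Section~\ref{sec:hardy} treats Hardy fields. Its analytic step is a fixed point argument for a factored linear operator, of the kind used in~\cite{ADH24}.

\section{Preliminaries}\label{sec:prelim}

Our notation is that of~\cite{ADH17}. The letter $\eta$ denotes a positive rational number that may be taken arbitrarily small.

\subsection{$H$-fields}
Let $K$ be a real closed $H$-field with constant field $C$, valuation ring $\cO$, and asymptotic couple $(\Gamma,\psi)$, and put $\Psi=\psi(\Gamma^{\neq})$. The map $\psi$ is a valuation on $\Gamma$ that is constant on archimedean classes and decreasing on $\Gamma^>$. The map $\alpha\mapsto\alpha'=\alpha+\psi(\alpha)$ is strictly increasing, and $\psi(\alpha)-\psi(\beta)=o(\alpha-\beta)$ for distinct nonzero $\alpha,\beta$~\cite[Lemma~6.5.4]{ADH17}.

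An element is \textbf{active} if it is $\succeq g^\dagger$ for some nonzero $g\not\asymp1$. Active elements stay active in $H$-field extensions. If $K$ has asymptotic integration, then conversely an element of $K$ that is active in an extension is active in $K$. The letter $\phi$ always denotes a positive active element, and $\delta=\phi^{-1}\partial$. ``For small $\phi$'' means for all $\phi\preceq\phi_0$, for some active $\phi_0$. If $f\preceq1$, then $f'\prec\phi$. Taking $f=\phi/\phi_0$ gives
\begin{equation}\label{eq:lambda}
\phi^\dagger-\phi_0^\dagger\prec\phi_0\qquad\text{whenever }\phi\preceq\phi_0.
\end{equation}
Call $u$ \textbf{$\phi_0$-small} if $u=0$, or $u\prec1$ and $u^\dagger\succeq\phi_0$. These elements form an ideal of $\cO$ that is closed under roots, and every $u\prec1$ is $\phi$-small for small $\phi$. Taking $f=|u|^\eta$ gives
\begin{equation}\label{eq:small}
|u|^\eta\prec\phi/\phi_0\qquad\text{if $u$ is $\phi_0$-small and $\phi$ is active in some extension of $K$.}
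\end{equation}
Put $\omega(y)=-(2y'+y^2)$. Direct computation gives
\begin{equation}\label{eq:omega}
\omega(-\phi^\dagger+\phi z)=\omega(-\phi^\dagger)-\phi^2(2\delta z+z^2).
\end{equation}
Suppose $K$ is ungrounded and $\Gamma\neq\{0\}$. Then $K$ is \textbf{$\lambda$-free} if no $f\in K$ satisfies $f+\phi^\dagger\preceq\phi$ for all $\phi$, and \textbf{$\omega$-free} if no $f\in K$ satisfies $f-\omega(-\phi^\dagger)\preceq\phi^2$ for all $\phi$. By~\eqref{eq:lambda} and~\eqref{eq:omega}, these conditions are unchanged if $\preceq$ is replaced by $\prec$, or if $\phi$ ranges only over a coinitial set of active elements.

\begin{fact}[{\cite[Sections~11.6 and~11.7]{ADH17}}]\label{fact:omega}
Liouville closed $H$-fields and $\omega$-free $H$-fields are $\lambda$-free, and $\lambda$-free $H$-fields have asymptotic integration. The union of a chain of $\omega$-free $H$-fields is $\omega$-free, and so is an ungrounded union of a chain of grounded $H$-fields. If $K$ is $\omega$-free and $E$ is an $H$-subfield with $\Gamma_E^<$ cofinal in $\Gamma^<$, then $E$ is $\omega$-free.
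\end{fact}

\subsection{Jets and norms}
Let $K$ be a real closed $H$-field. Put $J_ny=(y,y',\dots,y^{(n)})$; we omit $n$ when it is clear. We view differential polynomials of order at most $n$ as polynomials in $\by=(y_0,\dots,y_n)$, and linear differential operators as linear forms. For $m\in K^>$, the \textbf{$(m,\phi)$-coordinates} $z_0,\dots,z_n$ are the linear forms given by the operators $\delta^i\circ m^{-1}$. Thus $z_i(Jy)=\delta^i(y/m)$, and $z_i-y_i/(m\phi^i)$ involves only $y_0,\dots,y_{i-1}$.

Put $\nm{\by}_{m,\phi}=\max_i|z_i(\by)|$. For a homogeneous polynomial $P$, let $\nm{P}_{m,\phi}$ be the largest absolute value of a coefficient of $P$ in these coordinates. Its valuation is $v(P^\phi_{\times m})$ in the notation of~\cite{ADH17}. The entries of $\by$ and the coefficients of $P$ may lie in any ordered valued field extension of $K$. Up to $\asymp$, both norms depend only on $vm$ and $v\phi$.

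\begin{lemma}\label{lem:norm}
Let $m,g\in K^>$ with $u=m/g\prec1$, and let $\phi\preceq\phi_0$.
\begin{enumerate}
\item $u^{1+\eta}\nm{\by}_{m,\phi}\preceq\nm{\by}_{g,\phi}\preceq u^{1-\eta}\nm{\by}_{m,\phi}$.
\item $\nm{\by}_{m,\phi_0}\preceq\nm{\by}_{m,\phi}\preceq(\phi_0/\phi)^n\nm{\by}_{m,\phi_0}$.
\item If $\phi=\phi_0$ or $u$ is $\phi_0$-small, and $P$ is homogeneous of degree $d\geq1$, then
\[u^{d+\eta}\nm{P}_{g,\phi_0}\preceq\nm{P}_{m,\phi}\preceq u^{d-\eta}\nm{P}_{g,\phi_0}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
If $f=u^sh$ with $s\in\Q$ and $h\preceq1$, then $\delta f\preceq u^{s-\eta}$, because $\delta h\prec1$ and $\delta(u^\eta)\prec1$. Hence $\delta^i(u^{\pm1})\preceq u^{\pm1-\eta}$, and (i) follows from the Leibniz rule. For (ii), put $w=\phi/\phi_0$ and $\delta_0=w\delta$. Then $\delta_0w\prec w$ by~\eqref{eq:lambda}, so $\delta_0^i\in\cO[\delta]$ and $\delta^i\in w^{-i}\cO[\delta_0]$. Part (iii) follows from (i), (ii), and~\eqref{eq:small}.
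\end{proof}

The next lemma bounds the number of scales at which an operator can nearly annihilate an element. It is a variant of the bound on exceptional values in~\cite[Section~14.2]{ADH17}.

\begin{lemma}\label{lem:exceptional}
Let $A\in K[\partial]$ be nonzero of order at most $r$. There are no $g_0,\dots,g_r\in K^>$ such that $A(g_i)\prec\nm{A}_{g_i,\phi}$ for all $i$ and $(g_i/g_j)^\dagger\succeq\phi$ for all $i\neq j$.
\end{lemma}
\begin{proof}
The case $r=0$ is clear. Let $r>0$ and suppose that the $g_i$ exist. Renumber them so that $A(g_0)/g_0\preceq A(g_i)/g_i$ for all $i$. Subtracting $A(g_0)/g_0$ from $A$ preserves the hypotheses, so we may assume that $A=B\circ(\partial-g_0^\dagger)$.

For $i\geq1$ put $h_i=g_i(g_i/g_0)^\dagger$. Then $(\partial-g_0^\dagger)\circ g_i=h_i\circ(1+w_i\delta)$ with $w_i\preceq1$. Hence
\[B(h_i)=A(g_i)\prec\nm{A}_{g_i,\phi}\preceq\nm{B}_{|h_i|,\phi}.\]
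Also $v(h_i/h_j)=v(g_i/g_j)+o\big(v(g_i/g_j)\big)$, so $(h_i/h_j)^\dagger\asymp(g_i/g_j)^\dagger$. Thus $B$ and $|h_1|,\dots,|h_r|$ contradict the inductive hypothesis.
\end{proof}

\begin{fact}[{\cite[Theorems~6.0.1, 13.0.1, and~13.0.3, and Section~11.1]{ADH17}}]\label{fact:equalizer}
Let $P,Q\in K\{Y\}$ be nonzero and homogeneous of degrees $d\neq e$.
\begin{enumerate}
\item For each $\phi$ there is $g\in K^>$ with $\nm{P}_{g,\phi}\asymp\nm{Q}_{g,\phi}$.
\item If $K$ is $\omega$-free, then a single $g$ works for all small $\phi$.
\item If $K$ is $\omega$-free and $g\in K^>$, then there are $k\leq d$ and $c\in K^\times$ such that, for small $\phi$, both $\nm{P}_{g,\phi}$ and the coefficient of $z_0^{d-k}z_1^k$ in $P$ are $\asymp c\phi^k$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Chapter~14]{ADH17}}]\label{fact:newt}\
\begin{enumerate}
\item If $K$ is newtonian, $0\neq A\in K[\partial]$, and $f\in K$ satisfies $f\preceq\nm{A}_{g,\phi}$ for small $\phi$, then $A(y)=f$ for some $y\in K$ with $y\preceq g$.
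\item If $K$ is $\omega$-free and not newtonian, then it has a proper immediate differentially algebraic $H$-field extension.
\item If $K$ is closed, then each element of $K$ has the form $\omega(z)$ with $z\in K$, or $\omega(-\gamma^\dagger)+\gamma^2$ with $\gamma\in K^>$ active. Moreover, each monic operator over $K$ is a product of monic first order operators over $K[i]$.
\end{enumerate}
\end{fact}

Part (i) is the definition of newtonianity in degree one. The first assertion of (iii) is Schwarz closedness; for the second, see also~\cite{ADH24}.

\subsection{$H_T$-fields}
From now on $T$ is a complete, model complete, power bounded o-minimal theory extending the theory of real closed fields. Its language is $\cL$ and its field of exponents is $\Lambda$. Unless we say otherwise, \textbf{definable} means $\cL$-definable with parameters, so the derivation and the valuation are not allowed. We write $K\langle X\rangle$ for the $\cL$-definable closure of $K\cup X$. Independence and rank refer to this closure.

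A \textbf{$T$-derivation} on $K\models T$ is a derivation satisfying the chain rule for all $C^1$-functions that are definable without parameters and have open domain. An $H_T$-field is a model of $T$ with a $T$-derivation that makes it an $H$-field. We regard it as a structure in the language $\cL\cup\{\partial,\preceq\}$.

\begin{fact}[{\cite[Lemmas~2.3, 2.12, and~2.13]{FK21}}]\label{fact:Tder}
The constants of a $T$-derivation on $K$ form an elementary $\cL$-substructure. For each definable $C^1$-function $f$ with open domain there is a definable function $f^{[\partial]}$ such that $f(\by)'=f^{[\partial]}(\by)+\nabla f(\by)\cdot\by'$, in $K$ and in its extensions. If $\ba$ is independent over $K$, then the derivation extends uniquely to a $T$-derivation on $K\langle\ba\rangle$ with any prescribed values at $\ba$.
\end{fact}

So the valuation ring of an $H_T$-field is $T$-convex, and $\Gamma$ is a $\Lambda$-vector space with $\psi(\lambda\alpha)=\psi(\alpha)$ for $\lambda\in\Lambda^\times$. An element $b\in K$ is a \textbf{best approximation} to $a\notin K$ if $v(a-b)=\max v(a-K)$. The next fact combines the Wilkie inequality~\cite{vdD97} with the valuation and residue properties~\cite{DS00,Tyn03}; see~\cite[Section~2]{Kap23}.

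\begin{fact}\label{fact:wilkie}
Let $K\langle a\rangle$ be a proper extension of $T$-convex valued fields. The rank of the residue field extension and the $\Lambda$-dimension of $\Gamma_{K\langle a\rangle}/\Gamma$ have sum at most $1$. If $a$ has no best approximation in $K$, then $K\langle a\rangle$ is an immediate extension of $K$.
\end{fact}

In particular, if $m>0$ and $vm\notin\Gamma$, then $K\langle m\rangle$ has the same residue field as $K$ and has value group $\Gamma\oplus\Lambda vm$. As a valued $\cL$-structure, it is then determined by the cut of $vm$ in $\Gamma$.

\begin{fact}[\cite{Kap23}]\label{fact:kaplan}
Every $H_T$-field has a spherically complete immediate $H_T$-field extension, and a Liouville closed $H_T$-field extension with the same constant field.
\end{fact}

\section{Nests and their order}\label{sec:nests}

In this section $K$ is an $H_T$-field with asymptotic integration. A \textbf{ball} is a set $B(b,m)=\{y:y-b\preceq m\}$ with $b\in K$ and $m\in K^>$. A \textbf{nest} is a nonempty chain of balls with empty intersection in $K$. We always add to it every ball that contains one of its members. An element of an extension \textbf{fills} the nest if it lies in all these balls. An element outside $K$ with no best approximation in $K$ fills a nest.

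Fix a nest $\cN$. Call $m$ a \textbf{radius} if $B(b,m)\in\cN$ for some $b$; there is no $\prec$-least radius. Call $(b,m)$ an \textbf{approximation} if $B(b,m_1)\in\cN$ for some $m_1\prec m$. ``For \textbf{deep} $b$'' means for all $b\in K$ in some ball of $\cN$. For an approximation $(b,m)$ and active $\phi\in K$, define the \textbf{$n$-box}
\[\bB_n(b,m,\phi)=\{\by:\nm{\by-J_nb}_{m,\phi}\leq1\}.\]
This is a definable convex set with nonempty interior. It projects onto $\bB_{n-1}(b,m,\phi)$, and the fibers are intervals of length $2m\phi^n$.

If $(b_1,m_1)$ is an approximation with $m_1\prec m$, and $\phi_1\preceq\phi$, then by Lemma~\ref{lem:norm} every $\by\in\bB_n(b_1,m_1,\phi_1)$ satisfies $\nm{\by-J_nb}_{m,\phi}\prec1$. Hence any two $n$-boxes contain a third. Each $n$-box contains $J_nb$ for deep $b$, and it contains $J_na$ whenever $a$ fills $\cN$ in an $H$-field extension.

The \textbf{order} of $\cN$ is the least $r$ such that the $r$-boxes do not generate a complete $\cL$-type over $K$, and it is $\infty$ if there is no such $r$. If a nowhere dense definable set meets all $n$-boxes, then the order is at most $n$, since boxes have interior. So for $n$ below the order, every definable function of $y_0,\dots,y_n$ is $C^2$ on some box. Call a function $f$ \textbf{steady} on a box if either $f=0$ there, or $|f/c-1|\leq\epsilon$ there for some $c\in K^\times$ and some $\epsilon\prec1$ in $K$.

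\begin{lemma}\label{lem:order}
Let $r$ be the order of $\cN$. Then $r\geq1$, and the following hold.
\begin{enumerate}
\item Let $n<r$, and let $\ba$ be a point of a $T$-convex valued extension that lies in all $n$-boxes. Then $\ba$ is independent over $K$ and $K\langle\ba\rangle$ is an immediate extension of $K$. Hence each definable function of $y_0,\dots,y_n$ is steady on some box.
\item If $r<\infty$, there is a definable $G\colon K^r\to K$ such that each $r$-box contains the graph of $G$ over some $(r-1)$-box.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $n$. Suppose that $n\leq r$ and that (i) holds for $n-1$. Let $\ba$ lie in all $(n-1)$-boxes and put $E=K\langle\ba\rangle$; for $n=0$ take $E=K$. The fibers of the $n$-boxes over $\ba$ are intervals with endpoints in $E$, and any two contain a third that is shorter by an infinitesimal factor.

Suppose some $G(\ba)\in E$ lies in all these intervals. Then $n\geq1$, because $\cN$ has empty intersection. The graph of $G$ meets all $n$-boxes, so $n=r$. Since the $(r-1)$-boxes generate the type of $\ba$, we get (ii).

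Suppose instead that no element of $E$ lies in all the intervals. By o-minimality they generate a complete type over $E$, so $n<r$. An element $a_n$ lying in all of them has no best approximation in $E$. By Fact~\ref{fact:wilkie}, $E\langle a_n\rangle$ is an immediate extension of $E$. So each nonzero $f(\ba,a_n)$ satisfies $|f(\ba,a_n)/c-1|\leq\epsilon$ for some $c\in K^\times$ and some infinitesimal $\epsilon\in K$. This inequality then holds on a box.
\end{proof}

\begin{corollary}\label{cor:infinite}
If $\cN$ has infinite order and $a$ fills $\cN$ in an $H_T$-field extension, then $K\langle a,a',\dots\rangle$ is an immediate $H_T$-field extension of $K$ of infinite rank. Together with $a$, it is determined by $\cN$ up to isomorphism over $K$.
\end{corollary}

Now let $\cN$ have finite order $r$. Fix $G$ as in Lemma~\ref{lem:order}, and put $F=y_r-G(y_0,\dots,y_{r-1})$. Let $\ba$ lie in all $(r-1)$-boxes. Equip $K_{\cN}=K\langle\ba\rangle$ with the $T$-derivation extending $\partial$ for which $a=a_0$ satisfies $J_{r-1}a=\ba$ and $F(J_ra)=0$.

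\begin{lemma}\label{lem:KN}
$K_{\cN}$ is an immediate $H_T$-field extension of $K$ in which $a$ fills $\cN$. If $y$ fills $\cN$ in an $H_T$-field extension $L$ and $F(J_ry)=0$, then $a\mapsto y$ extends to an embedding $K_{\cN}\to L$ over $K$.
\end{lemma}
\begin{proof}
Let $f(\ba)\prec1$ and let $\phi\in K$ be active. We claim that $f(\ba)'\prec\phi$. By Fact~\ref{fact:Tder}, $f(\ba)'=W(\ba)$, where
\[W=f^{[\partial]}+\sum_{i<r-1}y_{i+1}\,\partial_if+G\,\partial_{r-1}f.\]
Take a box $\bB_{r-1}(b_0,m,\phi_1)$ with $\phi_1\preceq\phi$ on which $f$ is $C^1$ and $f$, $W$, $\partial_{r-1}f$ are steady. The mean value theorem on a fiber gives $m\phi_1^{r-1}\partial_{r-1}f\prec1$ on this box. For deep $b$ we have $F(J_rb)\preceq m\phi_1^r$ by Lemma~\ref{lem:order}(ii), and therefore
\[W(Jb)=f(Jb)'-\partial_{r-1}f(Jb)\,F(J_rb)\prec\phi.\]
Since $W$ is steady, the claim follows.

Each nonzero $h\in K_{\cN}$ has the form $c(1+\epsilon)$ with $c\in K^\times$ and $\epsilon\prec1$. If $h\not\asymp1$, the claim gives $h^\dagger\sim c^\dagger$. It follows that $h'>0$ for $h>\cO$ and that there are no new constants, so $K_{\cN}$ is an $H$-field. Finally, $J_{r-1}y$ has the same type over $K$ as $\ba$. The resulting $\cL$-embedding commutes with $\partial$, and it preserves the valuation by steadiness.
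\end{proof}

We will use the following observation twice.

\begin{lemma}\label{lem:scales}
Suppose a subset $Z$ of an extension of $K$ meets every ball of $\cN$ but no element of $Z$ fills $\cN$. Then for each $n$, every ball of $\cN$ contains $y_0,\dots,y_{n+1}\in Z$ with $y_0-y_{n+1}\succ\dots\succ y_n-y_{n+1}\neq0$.
\end{lemma}
\begin{proof}
Choose each $y_{i+1}$ in a ball of $\cN$ that omits $y_i$.
\end{proof}

\section{Nests of finite order}\label{sec:finite}

\subsection{Preservation of $\omega$-freeness}
Let $K$ be a $\lambda$-free $H_T$-field. By~\eqref{eq:lambda}, the balls $B(-\phi^\dagger,\phi)$ generate a nest, which we call the \textbf{$\lambda$-nest}. Each $(-\phi^\dagger,\phi)$ is an approximation, and every box contains $\bB_\phi=\bB_n(-\phi^\dagger,\phi,\phi)$ for small $\phi$. On $\bB_\phi$ we let $\bz$ be the $(\phi,\phi)$-coordinates of $\by-J(-\phi^\dagger)$, so that $\bB_\phi$ is given by $|z_i|\leq1$.

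Consider polynomial differential forms over $K$ in $y_0,y_1,\dots$, with $K$-linear exterior derivative $d$. Let $D$ be the derivation on these forms that extends $\partial$, sends $y_i$ to $y_{i+1}$, and commutes with $d$. Define
\[\theta_0=dy_0,\qquad\theta_{j+1}=\big(D+(j+1)y_0\big)\theta_j.\]
Then $\theta_j=dy_j+\sum_{i<j}p_{ji}\,dy_i$, where $p_{ji}\in\Z[y_0,\dots,y_{j-1}]$ has no constant term. We have $\theta_0=dW_0$ and $\theta_1=dW_1$, where $W_0=y_0$ and $W_1=y_1+y_0^2/2$. Moreover,
\begin{gather*}
d\theta_{j+1}=\big(D+(j+1)y_0\big)d\theta_j+(j+1)\,\theta_0\wedge\theta_j,\\
\big(D+(s+t+2)y_0\big)(\theta_s\wedge\theta_t)=\theta_{s+1}\wedge\theta_t+\theta_s\wedge\theta_{t+1}.
\end{gather*}
By induction, for $j\geq2$,
\begin{equation}\label{eq:MC}
d\theta_j=\sum_{s<t,\ s+t=j-1}e_{st}\,\theta_s\wedge\theta_t\qquad\text{with }e_{st}\in\N\text{ and }e_{0,j-1}>0.
\end{equation}
Since $y_0=-\phi^\dagger+\phi z_0$ and $Dz_i=\phi z_{i+1}$, another induction gives
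\begin{equation}\label{eq:cov}
\theta_j=\phi^{j+1}\Big(dz_j+\sum_{i<j}p_{ji}(\bz)\,dz_i\Big).
\end{equation}

\begin{proposition}\label{prop:lambda}
If $K$ is $\omega$-free, then its $\lambda$-nest has infinite order.
\end{proposition}
\begin{proof}
Suppose the order is $r<\infty$, and let $F=y_r-G$ be as in Section~\ref{sec:nests}. For a definable function $f$, write $df=\sum_jf_j\theta_j$ on a small box. The functions $F_0,\dots,F_r$ depend only on $y_0,\dots,y_{r-1}$, and $F_r=1$. A definable function of these variables is steady on small boxes, and so it has a well-defined valuation.

We claim that if $f$ is such a function and is nonzero on small boxes, then
\begin{equation}\label{eq:cauchy}
f_j\phi^{j+1}\prec f\qquad\text{for all $j<r$ and small $\phi$.}
\end{equation}
Take $\phi$ such that all $f_j$ are steady on $\bB_\phi$ and $|f/c-1|\leq\epsilon$ there, where $0<\epsilon\prec1$. Choose $k$ for which $f_k\phi^{k+1}$ is $\preceq$-largest; we may assume it is nonzero. By~\eqref{eq:cov}, $\partial f/\partial z_k\sim f_k\phi^{k+1}$ at points with infinitesimal $\bz$. The mean value theorem on the segment $0\leq z_k\leq\epsilon^{1/2}$ of the $z_k$-axis gives $f_k\phi^{k+1}\epsilon^{1/2}\preceq\epsilon c$. This proves~\eqref{eq:cauchy}.

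The valuations $vF_j+(j+1)v\phi$, for $F_j\neq0$, are affine functions of $v\phi$ with distinct slopes. The group $\Gamma$ is divisible and is the union of $\Psi^\downarrow$, which has no largest element, and $(\Gamma^>)'$, which has no least element. So there are $k\leq r$ and $0<\epsilon\prec1$ such that
\begin{equation}\label{eq:dominant}
F_j\phi^{j+1}\preceq\epsilon F_k\phi^{k+1}\qquad\text{for all $j\neq k$ and small $\phi$.}
\end{equation}
If $k\geq2$, then the coefficient of $\theta_0\wedge\theta_{k-1}$ in the identity $ddF=0$ gives, by~\eqref{eq:MC},
\[e_{0,k-1}F_k=(F_0)_{k-1}-(F_{k-1})_0.\]
By~\eqref{eq:cauchy}, $F_k\phi^{k+1}$ is then $\prec F_0\phi$ or $\prec F_{k-1}\phi^k$, contradicting~\eqref{eq:dominant}. Hence $k\leq1$.

Enlarging $\epsilon$, take $c\in K^\times$ with $|F_k/c-1|\leq\epsilon$ on small boxes. Fix a small $\phi_0$ such that $\epsilon$ is $\phi_0$-small. By~\eqref{eq:cov} and~\eqref{eq:dominant}, the partial derivatives of $F/c-W_k$ with respect to $\bz$ are $\preceq\epsilon\phi_0^{k+1}$ on $\bB_{\phi_0}$. So there is $h\in K$ with
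\[F/c-W_k+h\preceq\epsilon\phi_0^{k+1}\qquad\text{on }\bB_{\phi_0}.\]
Let $\phi\prec\phi_0$. Then $\epsilon\phi_0^{k+1}\prec\phi^{k+1}$ by~\eqref{eq:small}. The function $F$ has a zero in $\bB_\phi$, and $W_k$ varies by $\preceq\phi^{k+1}$ on $\bB_\phi$ by~\eqref{eq:cov}. Therefore
\[h-W_k\big(J(-\phi^\dagger)\big)\preceq\phi^{k+1}\qquad\text{for all }\phi\prec\phi_0.\]
For $k=0$ this contradicts $\lambda$-freeness. For $k=1$ it contradicts $\omega$-freeness, as $W_1(Jy)=-\omega(y)/2$.
\end{proof}

\begin{corollary}\label{cor:finiterank}
If $K$ is $\omega$-free, then so is every $H_T$-field extension $L$ of finite rank over $K$.
\end{corollary}
\begin{proof}
If some $y\in L$ has $\Gamma^<<vy<0$, then $-y^{\dagger\dagger}$ fills the $\lambda$-nest by~\eqref{eq:lambda}. This contradicts Proposition~\ref{prop:lambda} and Corollary~\ref{cor:infinite}. So $\Gamma^<$ is cofinal in $\Gamma_L^<$, and $L$ is ungrounded.

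Suppose $f\in L$ satisfies $f-\omega(-\phi^\dagger)\prec\phi^2$ for all active $\phi\in K$. For some $n$, the jet $J_nf$ lies in a nowhere dense set $X$ definable over $K$. Let $\Omega(\by)=-2(W_1,DW_1,\dots,D^nW_1)$. Since $\by\mapsto(y_0,\Omega(\by))$ is a polynomial automorphism of $K^{n+2}$, the set $\Omega^{-1}(X)$ is nowhere dense. Given $\phi$, put $u=(\omega(-\phi^\dagger)-f)/\phi^2\prec1$. By~\eqref{eq:omega}, the equation $\Omega(\by)=J_nf$ is equivalent to
\[2z_{i+1}+\sum_{j\leq i}\binom ijz_jz_{i-j}=\delta^iu\qquad(i=0,\dots,n).\]
Starting from $z_0=0$, we get a solution with all $z_i\prec1$. So $\Omega^{-1}(X)$ meets every $\bB_\phi$, contradicting Proposition~\ref{prop:lambda}.
\end{proof}

\subsection{The linear part dominates}
Let $K$ be $\omega$-free, and let $\cN$ be a nest of finite order $r$, with $F$ and $a\in K_{\cN}$ as in Section~\ref{sec:nests}. Write $A_p$ and $Q_p$ for the first and second differentials of $F$ at a point $p$, viewed as a linear form and a quadratic form. They depend only on the first $r$ coordinates of $p$, and $A_p$ is a monic operator of order $r$. On a box where $F$ is $C^2$, Taylor's theorem gives
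\begin{equation}\label{eq:taylor}
F(p+\mathbf h)=F(p)+A_p(\mathbf h)+\tfrac12Q_q(\mathbf h)\qquad\text{for some $q$ between $p$ and $p+\mathbf h$.}
\end{equation}

\begin{proposition}\label{prop:linear}
There are radii $m_0\prec g$, an active $\phi_0\in K$ such that $m_0/g$ is $\phi_0$-small, and an $r$-box $\bB$ on which $F$ is $C^2$, with the following property. In every $H_T$-field extension of $K$,
\[\nm{Q_q}_{m,\phi}\preceq(m/g)^{1/2}\nm{A_p}_{m,\phi}\qquad\text{for all }p,q\in\bB,\ 0<m\preceq m_0,\text{ and }\phi\preceq\phi_0.\]
\end{proposition}
\begin{proof}
Put $A=A_{Ja}$ and $Q=Q_{Ja}$. We first find a radius $g$ such that $\nm{Q}_{g,\phi}\preceq\nm{A}_{g,\phi}$ for small $\phi$. If $Q=0$, any radius will do, so assume $Q\neq0$. The field $K_{\cN}$ is $\omega$-free by Corollary~\ref{cor:finiterank}, and it has value group $\Gamma$. So Fact~\ref{fact:equalizer}(ii) gives $g\in K^>$ with $\nm{Q}_{g,\phi}\asymp\nm{A}_{g,\phi}$ for small $\phi$. We claim that $g$ is a radius.

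Suppose not. Then each box contains both $Jb$ and $J(b+g)$ for deep $b$. Let $f$ be a definable function of $y_0,\dots,y_{r-1}$, and let $f_g$ be its derivative in the direction $Jg$. Apply the mean value theorem between $Jb$ and $J(b+g)$, in a box where $f$ and $f_g$ are steady. It shows that $f_g(\ba)\prec f(\ba)$ unless both are zero.

In $(g,\phi)$-coordinates we have $Jg=(1,0,\dots,0)$, so $f_g=\partial f/\partial z_0$. Take for $f$ the functions $\partial F/\partial z_i$, whose values at $\ba$ are the coefficients of $A$. We find that each monomial $z_0z_i$ has coefficient $\prec\nm{A}_{g,\phi}$ in $Q$.

On the other hand, apply Fact~\ref{fact:equalizer}(iii) to $Q$ and to $A$. Since their norms are $\asymp$ for all small $\phi$, they have the same exponent $k$. As $A$ has degree one, $k\leq1$. So for small $\phi$, the coefficient of $z_0^2$ or of $z_0z_1$ in $Q$ is $\asymp\nm{A}_{g,\phi}$. This contradiction proves the claim.

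Now take a radius $m_0\prec g$, and take $\phi_0$ such that $m_0/g$ is $\phi_0$-small and $\nm{Q}_{g,\phi_0}\preceq\nm{A}_{g,\phi_0}$. Choose $\bB$ so that the functions $q\mapsto\nm{Q_q}_{g,\phi_0}$ and $p\mapsto\nm{A_p}_{g,\phi_0}$ are steady on it. Then $\nm{Q_q}_{g,\phi_0}\preceq\nm{A_p}_{g,\phi_0}$ for all $p,q\in\bB$, and Lemma~\ref{lem:norm}(iii) with $\eta=1/4$ finishes the proof.
\end{proof}

\section{$T$-newtonian $H_T$-fields}\label{sec:newt}

An $H_T$-field $K$ is \textbf{$T$-newtonian} if the following holds for every active $\phi\in K$ and every definable $C^2$-function $\Phi\colon(-1,1)^{r+1}\to K$. If
\begin{enumerate}[label=(N\arabic*)]
\item all second partial derivatives of $\Phi$ have absolute value at most $1$,
\item $\max_i|\partial_i\Phi(0)|\asymp1$, and
\item $\Phi(0)$ is $\phi$-small,
\end{enumerate}
then $\Phi(y,\delta y,\dots,\delta^ry)=0$ for some $y\prec1$ in $K$. This is a first-order axiom scheme, and it is preserved by unions of chains. The hypotheses (N1)--(N3) persist in $H_T$-field extensions.

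\begin{proposition}\label{prop:zero}
Let $K$ be $\omega$-free and let $\cN$ be a nest of finite order in $K$. Then $K_{\cN}$ is $\omega$-free, and it embeds over $K$ into every $T$-newtonian $H_T$-field extension $L$ of $K$.
\end{proposition}
\begin{proof}
The first claim is a case of Corollary~\ref{cor:finiterank}. Let $Z=\{y\in L:F(J_ry)=0\}$. By Lemma~\ref{lem:KN}, we need an element of $Z$ that fills $\cN$. We use the notation of Proposition~\ref{prop:linear}.

Let $m\preceq m_0$ be a sufficiently small radius. Take an approximation $(b,m_1)$ with $m_1\prec m$. Take $\phi\preceq\phi_0$ such that $m_1/m$ is $\phi$-small and $\bB_r(b,m,\phi)\subseteq\bB$. Let $\Phi$ be the function $\mathbf h\mapsto F(Jb+\mathbf h)/\nm{A_{Jb}}_{m,\phi}$, written in $(m,\phi)$-coordinates. It satisfies (N2), and it satisfies (N1) by Proposition~\ref{prop:linear}. In $K_{\cN}$ it vanishes at $J(a-b)$, whose coordinates are $\preceq(m_1/m)^{1/2}$. So it satisfies (N3) as well. Hence $Z$ meets $B(b,m)$, and so $Z$ meets every ball of $\cN$.

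Suppose no element of $Z$ fills $\cN$. Take $y_0,\dots,y_{r+1}\in Z$ as in Lemma~\ref{lem:scales}, so close together that their jets lie in $\bB$ and $d_i=y_i-y_{r+1}\preceq m_0$. Put $p=Jy_{r+1}$. Take $\phi\preceq\phi_0$ active in $L$ with $\phi\preceq(d_i/d_j)^\dagger$ for all distinct $i,j\leq r$. By~\eqref{eq:taylor} and Proposition~\ref{prop:linear}, for each $i\leq r$ there is $q\in\bB$ with
\[A_p(d_i)=-\tfrac12Q_q(Jd_i)\preceq\nm{Q_q}_{|d_i|,\phi}\prec\nm{A_p}_{|d_i|,\phi}.\]
This contradicts Lemma~\ref{lem:exceptional}.
\end{proof}

We now give two ways to verify the axiom. Suppose that $K$ is newtonian but not $T$-newtonian, as witnessed by $\Phi$ and $\phi$. Replacing $\partial$ by $\delta$, we arrange that $\phi=1$. We say ``small'' for ``$1$-small'' and write $\nm{\cdot}_g$ for $\nm{\cdot}_{g,1}$. Write $\Phi(y)$ for $\Phi(Jy)$, and $A_y$ for the differential of $\Phi$ at $Jy$.

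Let $y,d$ be small and $0<g\prec1$. Then $\Phi(y)$ is small and nonzero, and $\nm{A_y}_1\asymp1$. By Lemma~\ref{lem:norm},
\begin{equation}\label{eq:newton}
\Phi(y+d)-\Phi(y)-A_y(d)\preceq|d|^{2-\eta},\qquad\nm{A_{y+d}-A_y}_g\preceq|dg|^{1-\eta}.
\end{equation}
For $g=|\Phi(y)|^{3/4}$ and all $\phi\preceq1$ we have $\nm{A_y}_{g,\phi}\succeq g^{1+\eta}\succ\Phi(y)$. So Fact~\ref{fact:newt}(i) gives $d\preceq g$ with $A_y(d)=-\Phi(y)$. By~\eqref{eq:newton}, $y^+=y+d$ satisfies
\begin{equation}\label{eq:step}
y^+-y\preceq|\Phi(y)|^{3/4},\qquad\Phi(y^+)\preceq|\Phi(y)|^{4/3}.
\end{equation}

\begin{proposition}\label{prop:equiv}
An $\omega$-free $H_T$-field $K$ is $T$-newtonian if and only if it has no nest of finite order. In that case $K$ is newtonian.
\end{proposition}
\begin{proof}
If $K$ is $T$-newtonian, apply Proposition~\ref{prop:zero} with $L=K$ to see that it has no nest of finite order. Conversely, suppose there is no such nest. An element outside $K$ in an immediate $H$-field extension fills a nest. If it is a zero of a nonzero differential polynomial of order $n$, then the zero set of that polynomial meets all $n$-boxes, and the nest has finite order. So $K$ is newtonian by Fact~\ref{fact:newt}(ii).

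Suppose $K$ is not $T$-newtonian, and use the notation above. For small $y$ put $B_y=B(y,|\Phi(y)|^{3/4})$. If $z\in B_y$, then $\Phi(z)\preceq|\Phi(y)|^{1/2}$. Define $y_0=0$ and $y_{\xi+1}=y_\xi^+$. At a limit ordinal $\nu$, choose $y_\nu\in\bigcap_{\xi<\nu}B_{y_\xi}$ if possible. Then for $\xi<\nu$ we have
\[\Phi(y_\nu)\preceq|\Phi(y_{\xi+3})|^{1/2}\prec\Phi(y_\xi).\]
So $v\Phi(y_\xi)$ increases strictly and the balls decrease. The construction must stop at a limit ordinal, and it yields a nest. Each $r$-box of this nest contains $Jy_\xi$ for all large $\xi$, so $\Phi$ is steady on no box. By Lemma~\ref{lem:order}(i) the nest has finite order, a contradiction.
\end{proof}

The second criterion is an analogue of~\cite[Theorem~15.0.1]{ADH17}.

\begin{proposition}\label{prop:spherical}
A newtonian $H_T$-field $K$ that is a directed union of spherically complete $H_T$-subfields is $T$-newtonian.
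\end{proposition}
\begin{proof}
Suppose not, and use the notation above. Let $K_0$ be one of the subfields, large enough that the original $\phi$ is active in $K_0$ and $\Phi$ is definable over $K_0$. For small $y\in K_0$, Fact~\ref{fact:equalizer}(i) gives $g_y\in K_0^>$ with $\nm{A_y}_{g_y}\asymp\Phi(y)$. By Lemma~\ref{lem:norm}, $vg_y$ is unique and $g_y^{1+\eta}\preceq\Phi(y)\preceq g_y^{1-\eta}$.

If $d\in K_0$ and $d\preceq g_y$, then~\eqref{eq:newton} gives $\Phi(y+d)\preceq\Phi(y)$ and $\nm{A_{y+d}}_{g_y}\asymp\Phi(y)$. Hence $g_{y+d}\preceq g_y$. So $B(z,g_z)\subseteq B(y,g_y)$ whenever $z\in K_0\cap B(y,g_y)$. By spherical completeness and Zorn's lemma, we can choose such a $z$ with $B(z,g_z)$ minimal. Then
\begin{equation}\label{eq:stuck}
A_z(g_z)\prec\nm{A_z}_{g_z}.
\end{equation}
Otherwise $u=\Phi(z)/A_z(g_z)\asymp1$, and $d=-ug_z$ satisfies $A_z(d)\sim-\Phi(z)$. This would give $\Phi(z+d)\prec\Phi(z)$ and $g_{z+d}\prec g_z$, against minimality.

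Let $z_0$ be obtained in this way from $y=0$. Let $z_{i+1}$ be obtained from $y=z_i^+$, in a subfield large enough to contain it. Put $g_i=g_{z_i}$. By~\eqref{eq:step},
\[z_r-z_i\preceq|\Phi(z_i)|^{3/4},\qquad g_j/g_i\preceq|\Phi(z_i)|^{1/4}\quad\text{for }i<j\leq r.\]
So $g_j/g_i$ is small. By~\eqref{eq:newton} and~\eqref{eq:stuck}, $A=A_{z_r}$ satisfies $A(g_i)\prec\nm{A}_{g_i}$ for all $i\leq r$. This contradicts Lemma~\ref{lem:exceptional}.
\end{proof}

\section{Model completeness}\label{sec:mc}

\subsection{Three extension lemmas}
In this subsection $L$ and $L^*$ are $H_T$-fields with a common $H_T$-subfield $E$. If $C_E=C_L$ and $b$ is a best approximation in $E$ to $f\in L\setminus E$, then $v(f-b)\notin\Gamma_E$.

\begin{lemma}\label{lem:integral}
Suppose that $E$ has asymptotic integration and $C_E=C_L$. If $f\in L\setminus E$ and $f'\in E$, then $f$ fills a nest of finite order, and $E\langle f\rangle$ is an immediate $H_T$-field extension of $E$.
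\end{lemma}
\begin{proof}
A best approximation $b$ would have $v(f-b)\notin\Gamma_E$. But $v\big((f-b)'\big)\in\Gamma_E=(\Gamma_E^{\neq})'$, and $\alpha\mapsto\alpha'$ is injective. So there is no best approximation. Now use Fact~\ref{fact:wilkie} and Corollary~\ref{cor:infinite}.
\end{proof}

\begin{lemma}\label{lem:expint}
Suppose that $E$ has asymptotic integration. Let $f\in L$ and $f^*\in L^*$ be positive, with $f^\dagger=(f^*)^\dagger\in E$ and $vf\notin\Gamma_E$. Then $f\mapsto f^*$ extends to an $H_T$-field embedding $E\langle f\rangle\to L^*$ over $E$. Moreover, $\Psi_{E\langle f\rangle}\subseteq\Psi_E^\downarrow$.
\end{lemma}
\begin{proof}
Let $g\in E^>$. The element $s=f^\dagger-g^\dagger\in E$ is active in $L$, hence in $E$ and in $L^*$. So $f^*\not\asymp g$, and both $f\succ g$ and $f^*\succ g$ are equivalent to $s>0$. Thus $vf$ and $vf^*$ realize the same cut in $\Gamma_E$, and Fact~\ref{fact:wilkie} gives the embedding. The last claim holds because $\psi(vf-vg)=vs$.
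\end{proof}

\begin{lemma}\label{lem:tower}
Let $y_0\in L$ satisfy $y_0>C_L$, $vy_0^\dagger>\Psi_E$, and $y_0'=h(y_0)$ for a function $h$ definable over $E$. Let $y_1,y_2,\ldots\in L$ satisfy $y_{n+1}'=y_n^\dagger$. Then $E\langle y_0,y_1,\dots\rangle$ is an $\omega$-free $H_T$-field with value group $\Gamma_E\oplus\bigoplus_n\Lambda vy_n$. Together with the $y_n$, it is determined by $h$ up to isomorphism over $E$.
\end{lemma}
\begin{proof}
Inductively, $y_n^\dagger$ is positive and active, so $y_{n+1}>C_L$ and $y_{n+1}^\dagger=y_n^\dagger/y_{n+1}\prec y_n^\dagger$. Hence $-vy_n$ is positive and lies below all positive elements of $\Gamma_E+\sum_{i<n}\Lambda vy_i$. By Fact~\ref{fact:wilkie}, this determines $E\langle y_0,\dots,y_n\rangle$. That field is a grounded $H_T$-field in which $\max\Psi=vy_n^\dagger$. The union is $\omega$-free by Fact~\ref{fact:omega}.
\end{proof}

\subsection{The model companion}

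\begin{proposition}\label{prop:embed}
Let $L$ and $L^*$ be $T$-closed, with $L^*$ saturated in a cardinal greater than $|L|+|\cL|$. Let $E$ be an $\omega$-free $H_T$-subfield of $L$. Then every embedding $\imath\colon E\to L^*$ extends to an embedding $L\to L^*$. The extension can be chosen to agree with any given $\cL$-embedding $C_L\to C_{L^*}$ extending $\imath|_{C_E}$.
\end{proposition}
\begin{proof}
We identify $E$ with its image under $\imath$.

\emph{Step 0: constants.} By saturation, $C_L$ embeds into $C_{L^*}$ over $C_E$; fix any such embedding. For $c\in C_L\setminus C_E$, the cut of $c$ over $C_E$ determines its cut over $E$. By Fact~\ref{fact:wilkie}, $E\langle c\rangle$ is an $H_T$-field with constant field $C_E\langle c\rangle$ and value group $\Gamma_E$. It is $\omega$-free by Corollary~\ref{cor:finiterank}. Adding one constant at a time, we extend $\imath$ to $E\langle C_L\rangle$.

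By Zorn's lemma, we may now assume that $C_E=C_L$ and that $\imath$ does not extend to any larger $\omega$-free $H_T$-subfield of $L$. We show that $E=L$.

\emph{Step 1: $E$ has no nest of finite order.} For such a nest $\cN$, the $\omega$-free field $E_{\cN}$ would embed over $E$ into both $L$ and $L^*$, by Proposition~\ref{prop:zero}. By Lemma~\ref{lem:integral}, it follows that $E$ is closed under integration.

\emph{Step 2: $\Gamma_E^<$ is cofinal in $\Gamma_L^<$.} Suppose $y_0\in L^>$ has $\Gamma_E^<<vy_0<0$. Put $\gamma=y_0^\dagger$. Then $\gamma$ is active and is $\prec$ every active element of $E$, so $v\gamma\notin\Gamma_E$. Take $z\in L$ with $z'=\gamma^\dagger$. By saturation, choose $y_0^*,\gamma^*,z^*\in L^*$ with the same properties.

For $\ell\in E$ with $\ell>C_E$, take $z_\ell\in E$ with $z_\ell'=(\ell')^\dagger$. By~\eqref{eq:lambda} we have $(z-z_\ell)'\prec\ell'$, so $z-z_\ell\prec\ell$. The same holds for $z^*$. No $w\in E$ lies in all the balls $B(z_\ell,\ell)$: the elements $\ell'$ are coinitial among the active elements of $E$, so $-w'$ would contradict $\lambda$-freeness. Hence these balls generate a nest filled by both $z$ and $z^*$.

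By Step~1 this nest has infinite order. Corollary~\ref{cor:infinite} embeds the immediate extension $E_1=E\langle z,z',\dots\rangle$ into $L^*$ with $z\mapsto z^*$. Lemma~\ref{lem:expint} extends the embedding to $E_2=E_1\langle\gamma\rangle$ with $\gamma\mapsto\gamma^*$, and shows that $v\gamma>\Psi_{E_2}$. Since $y_0'=\gamma y_0$, Lemma~\ref{lem:tower} extends it to the $\omega$-free field $E_2\langle y_0,y_1,\dots\rangle$. This contradicts maximality.

By Fact~\ref{fact:omega}, every $H_T$-subfield of $L$ containing $E$ is now $\omega$-free.

\emph{Step 3: each $f\in L\setminus E$ has a best approximation in $E$.} Otherwise $f$ fills a nest, which has infinite order by Step~1. By saturation this nest is also filled in $L^*$, and Corollary~\ref{cor:infinite} contradicts maximality.

\emph{Step 4: $E$ is Liouville closed.} Suppose $f\in L^>\setminus E$ and $f^\dagger\in E$. If $vf\in\Gamma_E$, then a best approximation $b$ gives $f=b(1+\epsilon)$ with $\epsilon\prec1$ and $v\epsilon\notin\Gamma_E$. But $\epsilon'\sim f^\dagger-b^\dagger\in E$, which contradicts asymptotic integration. So $vf\notin\Gamma_E$. Take $f^*>0$ in $L^*$ with $(f^*)^\dagger=f^\dagger$. Then Lemma~\ref{lem:expint} contradicts maximality.

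\emph{Step 5: $E=L$.} This step adapts~\cite[Section~16.1]{ADH17}. Let $f\in L^\times$ with $vf\notin\Gamma_E$. By Step~4 we have $f^\dagger\notin E$, and a best approximation to $f^\dagger$ has the form $a^\dagger$ with $a\in E^\times$. So $f=am$, where $m>0$ and $vm^\dagger\notin\Gamma_E$. If $E\neq L$, then by Step~3 we can start this process and iterate it. We get $m_n\in L^>$ and $a_{n+1}\in E^\times$ with
\[m_n^\dagger=a_{n+1}m_{n+1},\qquad vm_n\notin\Gamma_E,\qquad vm_n^\dagger\notin\Gamma_E\qquad(n\in\N).\]
Put $\beta_n=vm_n$. Since $\psi(\beta_n)\notin\Gamma_E$, we have $\psi(\beta_n+\alpha)\leq\psi(\beta_n)$ for all $\alpha\in\Gamma_E$. By Step~2, some active $\phi\in E$ satisfies $\phi\prec m_n^\dagger$. Then~\eqref{eq:lambda} gives
\[m_{n+1}^\dagger\preceq m_{n+1}^\dagger+(a_{n+1}/\phi)^\dagger=(m_n^\dagger/\phi)^\dagger\prec m_n^\dagger.\]
So $\psi(\beta_n)$ increases strictly. Hence, for $\alpha\in\Gamma_E$ and $\lambda_k\neq0$, a finite sum $\alpha+\sum_{n\geq k}\lambda_n\beta_n$ with $\lambda_n\in\Lambda$ is nonzero and has the sign of $\alpha+\lambda_k\beta_k$. By Fact~\ref{fact:wilkie}, $E\langle m_0,m_1,\dots\rangle$ is an $H_T$-field with value group $\Gamma_E\oplus\bigoplus_n\Lambda\beta_n$.

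Choose $m_0^*\in L^*$ realizing the cut of $m_0$ over $E$, and put $m_{n+1}^*=(m_n^*)^\dagger/a_{n+1}$. Suppose $m_n^*$ realizes the cut of $m_n$. By Step~2, there is an element of $\Gamma_E$ strictly between $\beta_n$ and any given element of $\Gamma_E$. So $vm_n^*$ realizes the cut of $\beta_n$ in $\Gamma_E$. For $a\in E^>$, both $m_n^\dagger>a^\dagger$ and $(m_n^*)^\dagger>a^\dagger$ are then equivalent to $m_n\succ a$. Every element of $E$ has the form $a^\dagger$, so $m_{n+1}^*$ realizes the cut of $m_{n+1}$.

The preceding paragraph on signs therefore applies to the $m_n^*$ as well, and gives the same signs. By Fact~\ref{fact:wilkie}, $m_n\mapsto m_n^*$ extends $\imath$ to $E\langle m_0,m_1,\dots\rangle$, contradicting maximality.
\end{proof}

\begin{lemma}\label{lem:exist}
Every $H_T$-field has a $T$-closed extension with the same constant field.
\end{lemma}
\begin{proof}
All extensions in this proof preserve the constant field. By Fact~\ref{fact:kaplan}, we may assume that the given field $K$ is spherically complete and has asymptotic integration. Let $L$ be a Liouville closed extension. By~\cite[Lemma~11.5.14]{ADH17}, there is $\gamma\in L^>$ with $\gamma^\dagger\in K$ and $\Psi<v\gamma<(\Gamma^>)'$. Take $w\in L$ with $w'=\gamma$ and $w\not\asymp1$. Then $|vw|<\Gamma^>$. By Lemma~\ref{lem:expint}, Lemma~\ref{lem:tower} applies to $K\langle\gamma\rangle$ and $y_0=|w|^{\pm1}\succ1$. It gives an $\omega$-free extension of $K$.

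An $\omega$-free $H_T$-field has an $\omega$-free Liouville closed extension: adjoin integrals and exponential integrals one at a time inside a Liouville closed extension, and use Corollary~\ref{cor:finiterank}. It also has a maximal $\omega$-free immediate $H_T$-field extension. That extension has no nest of finite order, so it is $T$-newtonian by Proposition~\ref{prop:equiv}. Alternate these two constructions countably many times and take the union.
\end{proof}

\begin{theorem}\label{thm:main}
The theory of $T$-closed $H_T$-fields is the model companion of the theory of $H_T$-fields. Two models with a common $\omega$-free $H_T$-subfield $E$ are elementarily equivalent over $E$. The theory has exactly two completions, according to whether or not the derivation is small.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:embed}, each model is existentially closed in every larger model. So the theory is model complete, and it is the model companion by Lemma~\ref{lem:exist}. The second claim follows from Proposition~\ref{prop:embed} and model completeness.

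Let $L$ and $L^*$ be models with $L^*$ sufficiently saturated, and embed $C_L$ into $C_{L^*}$. If both derivations are small, then each field contains an element $y_0$ above its constants with $y_0'=1$. If neither is small, each contains such an element with $y_0'=y_0^2$, namely the reciprocal of the infinitesimal integral of $-1$. In either case Lemma~\ref{lem:tower} with $E=C_L$ gives a common $\omega$-free $H_T$-subfield. Both cases occur, since replacing $\partial$ by $g\partial$ with $g>0$ preserves the axioms.
\end{proof}

\subsection{Constant powers and exponentials}
In this subsection $T=\Th(\cR)$, where $\cR$ is a polynomially bounded o-minimal expansion of the real field that defines the restriction of $\exp$ to $[-1,1]$. Put $T_{\exp}=\Th(\cR,\exp)$.

\begin{fact}[{\cite[Theorem~B]{DS00}; see also~\cite{DMM94}}]\label{fact:DS}
The theory $T_{\exp}$ is model complete in $\cL\cup\{\exp\}$. It is axiomatized over $T$ by saying that $\exp$ is an ordered group isomorphism $K\to K^>$ extending the restricted exponential, that $\exp x\geq x^n$ for $x\geq n^2$, and that $\exp(\lambda x)=(\exp x)^\lambda$ for $\lambda\in\Lambda$.
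\end{fact}

An \textbf{exponential $H_T$-field} is an $H_T$-field expanded to a model of $T_{\exp}$ such that $(\exp f)^\dagger=f'$. A \textbf{power $H_T$-field} is an $H_T$-field with a constant $\ee\in C^>$ and a constant power map $K^>\times C\to K^>$ as in~\cite{Kap24}. That is,
\[f^{c+d}=f^cf^d,\quad(f^c)^d=f^{cd},\quad(fg)^c=f^cg^c,\quad(f^c)^\dagger=cf^\dagger,\quad f\sim1\Rightarrow f^c\sim1.\]
We also require that $f^c$ be the definable power when $c\in\Lambda$, and that $c\mapsto\ee^c$ make $C$ a model of $T_{\exp}$. The value group of a power $H_T$-field is a $C$-vector space, with $\psi(c\alpha)=\psi(\alpha)$ for $c\neq0$. For $f\sim1$, both $\log f$ and $f^c$ are given by $\cL$-definable functions of $f$ and $c$.

\begin{proposition}\label{prop:embedexp}
Proposition~\ref{prop:embed} holds for exponential $H_T$-fields, provided that $E$ is closed under $\log$, $C_E$ is closed under $\exp$, and all embeddings are required to commute with $\log$. It also holds in the category of power $H_T$-fields. In both cases the given embedding of $C_L$ must commute with $\exp$.
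\end{proposition}
\begin{proof}
We repeat the proof of Proposition~\ref{prop:embed}. In Step~0, Fact~\ref{fact:DS} lets us embed $C_L$ as a model of $T_{\exp}$. After that we take $E$ maximal among the subfields and embeddings allowed here. Each step produces an $\omega$-free field $E'\supseteq C_L$ and an embedding $\jmath$ of it. We must make $E'$ and $\jmath$ respect the additional structure.

\emph{The exponential case.} Call $m\in E'$ \emph{good} if $m>0$, $\log m\in E'$, and $\jmath(\log m)=\log\jmath(m)$. The good elements form a group that is closed under powers from $\Lambda$ and contains all positive elements $\asymp1$. So it suffices that their valuations span $\Gamma_{E'}$. This is automatic in Steps~0, 1, and~3, where the value group does not grow. In Step~2, take $z=\log\gamma$ and $y_{n+1}=\log y_n$, and do the same in $L^*$. In Step~4, we have $\log f\in E$ because $E$ is closed under integration, and we take $f^*=\exp\imath(\log f)$.

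In Step~5, let $H_k$ be the smallest $H_T$-subfield of $L$ that contains $E$ and all $m_n$ with $n\geq k$ and is closed under integration. Then $H_{k+1}\subseteq H_k$, and each $H_k$ is $\omega$-free. By Lemma~\ref{lem:integral}, the value group of $H_k$ is $\Gamma_E\oplus\bigoplus_{n\geq k}\Lambda\beta_n$. Since $(\log m_k)'=a_{k+1}m_{k+1}$, we have
\[\log m_k\in H_{k+1},\qquad vm_k\notin\Gamma_{H_{k+1}}.\]
Let $\jmath$ be any $H_T$-field embedding of $H_{k+1}$ into $L^*$ over $E$. By Lemma~\ref{lem:expint}, it extends to $H_{k+1}\langle m_k\rangle$ with $m_k\mapsto\exp\jmath(\log m_k)$. By Proposition~\ref{prop:embed}, it extends further to $H_k$.

Given $N$, start with an arbitrary embedding of $H_{N+1}$ over $E$ and apply this for $k=N,N-1,\dots,0$. We obtain an embedding of $H_0$ for which $m_0,\dots,m_N$ are good. By saturation, there is an embedding of $H_0$ over $E$ for which all $m_n$ are good. Take $E'=H_0$.

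\emph{The power case.} We claim that in each step there are positive $g_i\in E'$ whose valuations are $C_L$-linearly independent, and $\Lambda$-subspaces $V_i\subseteq C_L$ containing $1$, such that
\[\Gamma_{E'}=\bigoplus_iV_i\,vg_i,\qquad g_i^c\in E'\ \text{ and }\ \jmath(g_i^c)=\jmath(g_i)^{\jmath(c)}\quad\text{for }c\in V_i.\]
Granting this, adjoin the elements $g_i^c$ one at a time, with $c$ running through a $\Lambda$-basis of a complement of $V_i$ in $C_L$. Each has a new valuation. So Lemma~\ref{lem:expint} extends $\jmath$ by $g_i^c\mapsto\jmath(g_i)^{\jmath(c)}$, and Corollary~\ref{cor:finiterank} preserves $\omega$-freeness. In the resulting field, every positive element is a product of a constant, an element $\sim1$, and constant powers of the $g_i$. Hence this field is closed under constant powers, and the embedding respects them.

For the claim, first take $g_i\in E^>$ whose valuations form a $C_E$-basis of $\Gamma_E$, with $V_i=C_E$. These valuations stay independent over $C_L$; compare~\cite[Section~2]{Kap24}. Indeed, the $C_E$-span of finitely many $g_i^\dagger$ has a basis whose members have distinct valuations, and all its nonzero elements are active. So every nontrivial $C_L$-linear combination of the $g_i^\dagger$ is active. This settles Steps~0, 1, and~3. In Steps~2, 4, and~5, add the elements $\gamma,y_0,y_1,\dots$, or $f$, or $m_0,m_1,\dots$, with $V_i=\Lambda$. Now $\Gamma_E$ is a $C_L$-subspace, so the comparisons of $\psi$-values that gave independence over $\Lambda$ also give independence over $C_L$.
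\end{proof}

\begin{theorem}\label{thm:mainexp}
The theory of $T$-closed exponential $H_T$-fields and the theory of $T$-closed power $H_T$-fields are model complete. Each becomes complete once we specify whether the derivation is small. Two models of either theory are elementarily equivalent over any common subfield $E$ as in Proposition~\ref{prop:embedexp}. The first theory is the model companion of the theory of exponential $H_T$-fields.
\end{theorem}
\begin{proof}
Argue as for Theorem~\ref{thm:main}, using Proposition~\ref{prop:embedexp}. For completeness, embed $C_L$ as a model of $T_{\exp}$. Then take $y_{n+1}=\log y_n$ in the exponential case, and close off under powers as above in the power case.

For the last claim, let $K$ be an exponential $H_T$-field, and let $L$ be a $T$-closed extension with $C_L=C$. Choose $m_i\in L^>$ whose valuations form a $\Lambda$-basis of $\Gamma_L$ over $\Gamma$, and let $\log m_i$ be any integral of $m_i^\dagger$. Every positive element of $L$ is a product of an element of $K^>$, an element $\sim1$, and $\Lambda$-powers of the $m_i$. So $\log$ extends to a homomorphism $L^>\to L$ that respects powers from $\Lambda$, agrees with the definable logarithm on elements $\sim1$, and satisfies $(\log f)'=f^\dagger$. It is onto because $L$ is Liouville closed. For $f>C$, the identity gives $C<\log f\prec f^\eta$. On the elements $\sim c$, for $c\in C^>$, it is given by a function definable over $C$. The axioms in Fact~\ref{fact:DS} follow from these properties.
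\end{proof}

\begin{corollary}\label{cor:stable}
Let $K$ be $T$-closed. Every subset of $C^n$ definable with parameters in $(K,\partial,\preceq)$ is definable in the $\cL$-structure $C$. For $T$-closed exponential or power $H_T$-fields, the same holds with $(C,\exp)$ in place of $C$.
\end{corollary}
\begin{proof}
Let $K^*$ be a sufficiently saturated elementary extension of $K$. Let $c_1,c_2$ be tuples of constants of $K^*$ with the same type over $C$ in $T$, respectively in $T_{\exp}$. Take a small elementary substructure $L$ of $K^*$ containing $K$ and $c_1$. Proposition~\ref{prop:embed} or~\ref{prop:embedexp} gives an embedding $L\to K^*$ over $K$ with $c_1\mapsto c_2$, and it is elementary by model completeness. So $c_1$ and $c_2$ have the same type over $K$, and the result follows by compactness.
\end{proof}

\subsection{Transseries}

\begin{corollary}\label{cor:transseries}
Let $T=\Th(\R_{\an})$. Then $\T_{\an}$ is $T$-closed with small derivation. Hence $\T_{\an}$, $\T_{\an,\pow}$, and $\T_{\an,\exp}$ are model complete, and Corollary~\ref{cor:stable} applies to them.
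\end{corollary}
\begin{proof}
The theory $T$ is model complete and polynomially bounded, and $\T_{\an,\exp}$ is an exponential $H_T$-field~\cite{DMM94,DMM97,DMM01,Kap23}. So $\T_{\an,\pow}$ is a power $H_T$-field. The $H$-field $\T$ is closed and has small derivation. By~\cite[Appendix~A]{ADH17}, it is an increasing union of differential subfields that are Hahn fields $\R[[\mathfrak G]]$, with $\mathfrak G$ a divisible group of transmonomials. These subfields are spherically complete, and they are $H_T$-subfields by~\cite{DMM94}. So $\T_{\an}$ is $T$-newtonian by Proposition~\ref{prop:spherical}. Now apply Theorems~\ref{thm:main} and~\ref{thm:mainexp}.
\end{proof}

\section{Hardy fields and transfer}\label{sec:hardy}

In this section $\cR$ is a polynomially bounded o-minimal expansion of the real field, in a language where $T=\Th(\cR)$ is model complete. An $\cR$-Hardy field $H$ is an $H_T$-field with small derivation. An $\cL$-sentence with parameters from $H$ holds in $H$ exactly when it holds in $\cR$ after evaluating the parameters at all large $x$; see~\cite[Section~5]{DMM94}.

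A tuple $\mathbf g$ of germs \textbf{has a type over $H$} if each $\cL$-formula over $H$ is eventually true or eventually false at $\mathbf g(x)$. The germs obtained by applying definable functions to $H$ and $\mathbf g$ then form a model $H\langle\mathbf g\rangle$ of $T$. If moreover $\mathbf g$ is $C^1$ and $\mathbf g'$ has its entries in $H\langle\mathbf g\rangle$, then $H\langle\mathbf g\rangle$ is an $\cR$-Hardy field, by $C^1$-cell decomposition and the chain rule. By o-minimality, a single germ has a type over such a model as soon as it is eventually comparable with each of its elements.

Fix a maximal $\cR$-Hardy field $H$, and a maximal Hardy field $M\supseteq H$. By~\cite{ADH24}, $M$ is a closed $H$-field. By the remarks above, $H$ contains every $y\in M$ with $y'\in H\langle y\rangle$. In particular, $H$ is Liouville closed and is closed under $\exp$ and $\log$.

\begin{lemma}\label{lem:hardyomega}
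$H$ is $\omega$-free.
\end{lemma}
\begin{proof}
Suppose $f\in H$ satisfies $f-\omega(-\phi^\dagger)\prec\phi^2$ for all active $\phi\in H$. Apply Fact~\ref{fact:newt}(iii) in $M$. If $f=\omega(z)$ with $z\in M$, then $z\in H$. Writing $z=-\phi^\dagger+\phi u$, we get $2\delta u+u^2\prec1$ from~\eqref{eq:omega}. This forces $u\preceq1$ for every $\phi$, contradicting the $\lambda$-freeness of $H$.

So $f=\omega(-\gamma^\dagger)+\gamma^2$ with $\gamma\in M^>$ active. If some active $\phi\in H$ had $\phi\prec\gamma$, then~\eqref{eq:lambda} and~\eqref{eq:omega} would give $f-\omega(-\phi^\dagger)\sim\gamma^2\succ\phi^2$. Hence $\gamma$ is $\prec$ every active element of $H$, and $v\gamma\notin\Gamma_H$. By~\eqref{eq:lambda}, $z=-\gamma^\dagger$ fills the $\lambda$-nest of $H$.

By Lemma~\ref{lem:order} with $n=0$, each nonzero germ in $H\langle z\rangle$ is asymptotic to an element of $H$. So $\gamma$ is comparable with each of these germs, and $(z,\gamma)$ has a type over $H$. Since $\gamma'=-z\gamma$ and $2z'=\gamma^2-z^2-f$, the field $H\langle z,\gamma\rangle$ is an $\cR$-Hardy field. This contradicts maximality.
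\end{proof}

\begin{theorem}\label{thm:hardy}
Every maximal $\cR$-Hardy field is $T$-closed.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:hardyomega} and Proposition~\ref{prop:equiv}, it remains to show that $H$ has no nest of finite order. Suppose $\cN$ is a nest of order $r<\infty$. It suffices to find a $C^r$-germ $y$ such that $J_{r-1}y$ lies eventually in each box and $y^{(r)}$ is a definable function of $J_{r-1}y$ over $H$. For then $J_{r-1}y$ has a type over $H$, and $H\langle J_{r-1}y\rangle$ is an $\cR$-Hardy field properly containing $H$. We use the notation of Proposition~\ref{prop:linear} and distinguish two cases.

\emph{Case 1: for some radius $m_1\preceq m_0$, the element $m_1(m_1/g)^{1/4}$ is not a radius.} Put $u=m_1/g$. Fix a deep $b$, put $A=A_{Jb}$, and let $P(Y)=F(Jb)+A(Y-b)$. By~\eqref{eq:taylor} and Proposition~\ref{prop:linear}, in $H_{\cN}$ we have $P(a)\preceq u^{1/2}\nm{A}_{m_1,\phi_0}$. Let $m$ be any radius, so that $m\succ m_1u^{1/4}$. For all $\phi\preceq\phi_0$ active in $M$, Lemma~\ref{lem:norm}(iii) gives
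\[\nm{A}_{m,\phi}\succeq u^{1/4+\eta}\nm{A}_{m_1,\phi_0}\succ P(a).\]
Take an approximation $(b^*,m^*)$ with $m^*\prec m$, and take $\phi_1\in H$ such that $m^*/m$ is $\phi_1$-small. Then $A(b^*-a)\preceq\nm{A}_{m^*,\phi_1}\preceq\nm{A}_{m,\phi}$ for all $\phi\preceq\phi_1$ active in $M$. Thus $P(b^*)\preceq\nm{A}_{m,\phi}$ for small $\phi$ in $M$. By Fact~\ref{fact:newt}(i), $P$ has a zero in $M$ lying in $B(b^*,m)$.

So the zeros of $P$ in $M$ meet every ball of $\cN$. They form a real affine space of dimension at most $r$, so their nonzero differences have at most $r$ distinct valuations. By Lemma~\ref{lem:scales}, some zero $y$ fills $\cN$. This $y$ is as required, since $A$ is monic of order $r$.

\emph{Case 2: $m(m/g)^{1/4}$ is a radius for every radius $m\preceq m_0$.} Divide the nest by $g$, and take $-\log(m_0/g)$ as the new independent variable. These operations preserve the maximality of $H$ and the order of the nest. Now $\ee^{-x}$ is a radius, and the set $\fM$ of radii $m\preceq\ee^{-x}$ is closed under products. Let $F=y_r-G$ belong to this new nest. By Lemma~\ref{lem:norm} and~\eqref{eq:small}, the boxes generate the same filter as the \emph{cubes}
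\[\{\by:|y_i-b^{(i)}|\leq m\text{ for all }i\},\qquad m\in\fM,\quad(b,m^2)\text{ an approximation}.\]

\emph{The linearized equation.} By Lemma~\ref{lem:order}(ii), $G$ varies by at most $1$ on small cubes, and for each $m\in\fM$ we have $F(Jb)\prec m$ for deep $b$. Apply the mean value theorem on a cube where the partial derivatives of $G$ of order at most two are steady. It gives $N$ with $1/N\in\fM$ that bounds the first and second partial derivatives of $G$ on this cube.

Let $A\in H[\partial]$ be any monic operator of order $r$ with coefficients $\preceq N$. Factor it as $A=(\partial-c_1)\cdots(\partial-c_r)$ with $c_j\in M[i]$, and put $L_j=(\partial-c_{j+1})\cdots(\partial-c_r)$, so that $L_0=A$ and $L_r=1$. We have $c_r\preceq N$, since otherwise $c_r^r$ would be the unique dominant term of the Riccati polynomial of $A$ at its zero $c_r$. Divide by $\partial-c_r$ and repeat, using that $c\preceq N^l$ implies $c'\preceq N^{l+1}$. This gives $N_1=N^k$, with $k\geq1$ depending only on $r$, such that $L_1,\dots,L_r$ and $1,\partial,\dots,\partial^{r-1}$ are linear combinations of each other with coefficients $\prec N_1$.

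Inside the cube above, choose a cube of size $\mu\prec N^{-1}N_1^{-2}$, and let $A$ be the differential of $F$ at its center. For deep $b$, the function
\[R_b(\mathbf d)=A(\mathbf d)-F(Jb+\mathbf d)\]
depends only on $d_0,\dots,d_{r-1}$. For $\max_i|d_i|\leq\mu/2$ it is Lipschitz with constant $N_1^{-2}$ in the maximum norm. These statements hold pointwise for large $x$. We may take the parameters of $G$ to be independent over $\R$, and then, for a small enough cube, $R_b$ is jointly continuous in $x$ and $\mathbf d$. The equation $F(J(b+d))=0$ is equivalent to $A(d)=R_b(J_{r-1}d)$.

Put $U_j=\exp\int c_j$, so $|U_j|\in M$. Call $j$ \emph{recessive} if $|U_j|\prec m$ for all $m\in\fM$, and \emph{dominant} otherwise. Choose $m_*\in\fM$ with $N_1m_*\prec\mu$ and $\ee^xN_1^2m_*\prec|U_j|$ for all dominant $j$. On a half-line $[x_0,\infty)$, define right inverses of $\partial-c_j$ by
\[I_jf=U_j\int_\infty^xf/U_j\quad(j\text{ dominant}),\qquad I_jf=U_j\int_{x_0}^xf/U_j\quad(j\text{ recessive}).\]
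Let $m\in\fM$ with $m\preceq m_*$. For dominant $j$ we have $m/|U_j|\preceq\ee^{-x}$, so its logarithmic derivative is eventually at most $-1/2$. For recessive $j$ we have $m/|U_j|\succeq\ee^x$, so its logarithmic derivative is eventually at least $1/2$. Hence, if $x_0$ is large enough in terms of $m$,
\begin{equation}\label{eq:I}
|f|\leq m\ \Longrightarrow\ |I_jf|\leq2m,\qquad\text{and likewise with $m+sm_*$ in place of $m$, for all real $s\geq0$.}
\end{equation}

\emph{A solution.} Fix $b$ so deep that $F(Jb)\prec m_*$ and $J_r(b^*-b)\prec m_*$ for deep $b^*$. For a continuous real function $f$ on $[x_0,\infty)$ with $|f|\leq m_*$, put $d=\operatorname{Re}(I_r\cdots I_1f)$. Then $A(d)=f$, and $|d^{(i)}|\leq r2^rN_1m_*$ for $i<r$. For large $x_0$, the map $f\mapsto R_b(J_{r-1}d)$ sends this set of functions into itself and is a contraction for the norm $\sup|f|/m_*$. Its fixed point gives a $C^r$-germ $y=b+d$ with $F(J_ry)=0$ and $J_{r-1}(y-b)=O(N_1m_*)$.

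\emph{The solution lies in every box.} Let $m\in\fM$ with $m\prec m_*$, and take a deep $b^*$ with $F(Jb^*)\prec m$. Put $w_j=L_j(y-b^*)$. Then $w_j=O(N_1^2m_*)$ for $j\geq1$. Since $w_0=R_{b^*}(J_{r-1}(y-b^*))$, we have $w_0=O(m_*)$, and eventually
\begin{equation}\label{eq:w}
|w_0|\leq m+rN_1^{-1}\max_{j\geq1}|w_j|.
\end{equation}
Work on a half-line where~\eqref{eq:I} and~\eqref{eq:w} hold and $r2^rN_1^{-1}\leq1/2$. We show by induction on $j$ that $w_j=O(m_*)$ and $w_j=I_jw_{j-1}+O(m)$. Indeed, $w_j-I_jw_{j-1}$ is a constant multiple of $U_j$. If $j$ is recessive, it is $O(m)$. If $j$ is dominant, it is $O(N_1^2m_*)=o(|U_j|)$, and so it is zero.

For real $s>0$ let $\nm{w}_s=\sup|w|/(m+sm_*)$, which is finite for each $w_j$. By~\eqref{eq:I}, $\nm{w_j}_s\leq2\nm{w_{j-1}}_s+\kappa$, with $\kappa\in\R$ independent of $s$. By~\eqref{eq:w}, it follows that $\nm{w_0}_s\leq\frac12\nm{w_0}_s+\kappa'$, again with $\kappa'$ independent of $s$. Letting $s\to0$ gives $w_0=O(m)$, and then $w_j=O(m)$ for all $j$. Hence $J_{r-1}(y-b^*)=O(N_1m)$. Since $m$ was arbitrary and $\fM$ is closed under products, $J_{r-1}y$ lies eventually in each cube, and so in each box.
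\end{proof}

\begin{corollary}\label{cor:hardy}
All maximal $\cR$-Hardy fields are elementarily equivalent. If $\cR$ defines the restricted exponential, this remains true after adding $\exp$, or the constant power map and $\ee$. For $\cR=\R_{\an}$, the three theories are those of $\T_{\an}$, $\T_{\an,\exp}$, and $\T_{\an,\pow}$.
\end{corollary}
\begin{proof}
A maximal $\cR$-Hardy field is $T$-closed and has small derivation. It is closed under $\exp$ and $\log$, and when $\cR$ defines the restricted exponential, the axioms in Fact~\ref{fact:DS} hold pointwise. Apply Theorems~\ref{thm:main} and~\ref{thm:mainexp} and Corollary~\ref{cor:transseries}.
\end{proof}

\begin{corollary}\label{cor:transfer}
Let $H_0$ be an $\R_{\an}$-Hardy field closed under logarithms, and let $\imath\colon H_0\to\T_{\an}$ be an embedding that commutes with $\log$. Let $H\supseteq H_0$ be a maximal $\R_{\an}$-Hardy field. Then a sentence with parameters from $H_0$ holds in $(H,\exp)$ if and only if its image under $\imath$ holds in $\T_{\an,\exp}$.
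\end{corollary}
\begin{proof}
If $H_0=\R$, this is Corollary~\ref{cor:hardy}, since every real number is named in the language. Otherwise take $f\in H_0$ with $f>\R$. The iterated logarithms of $\imath(f)$ are coinitial among the positive infinite transseries, so $H_0$ is $\omega$-free by Fact~\ref{fact:omega}. Now apply Theorem~\ref{thm:mainexp} with $E=H_0$.
\end{proof}

Corollary~\ref{cor:transfer} applies to the field $H_0$ of germs definable in $\R_{\an,\exp}$, with the embedding from~\cite{DMM97,DMM01}. Consider a finite system of differential equations and inequalities built from such germs, restricted analytic functions, $\exp$, and $\log$. It has a solution in $\T$ if and only if it has a solution in some $\R_{\an,\exp}$-Hardy field containing $H_0$.

\begin{thebibliography}{DMM01}

\bibitem[AD02]{AD02} M.~Aschenbrenner and L.~van den Dries, \emph{$H$-fields and their Liouville extensions}, Math. Z. \textbf{242} (2002), 543--588.

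\bibitem[ADH17]{ADH17} M.~Aschenbrenner, L.~van den Dries, and J.~van der Hoeven, \emph{Asymptotic differential algebra and model theory of transseries}, Annals of Mathematics Studies 195, Princeton University Press, 2017.

\bibitem[ADH24]{ADH24} M.~Aschenbrenner, L.~van den Dries, and J.~van der Hoeven, \emph{The theory of maximal Hardy fields}, arXiv:2408.05232.

\bibitem[vdD97]{vdD97} L.~van den Dries, \emph{$T$-convexity and tame extensions II}, J. Symbolic Logic \textbf{62} (1997), 14--34.

\bibitem[DMM94]{DMM94} L.~van den Dries, A.~Macintyre, and D.~Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. \textbf{140} (1994), 183--205.

\bibitem[DMM97]{DMM97} L.~van den Dries, A.~Macintyre, and D.~Marker, \emph{Logarithmic-exponential power series}, J. London Math. Soc. \textbf{56} (1997), 417--434.

\bibitem[DMM01]{DMM01} L.~van den Dries, A.~Macintyre, and D.~Marker, \emph{Logarithmic-exponential series}, Ann. Pure Appl. Logic \textbf{111} (2001), 61--113.

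\bibitem[DS00]{DS00} L.~van den Dries and P.~Speissegger, \emph{The field of reals with multisummable series and the exponential function}, Proc. London Math. Soc. \textbf{81} (2000), 513--565.

\bibitem[FK21]{FK21} A.~Fornasiero and E.~Kaplan, \emph{Generic derivations on o-minimal structures}, J. Math. Log. \textbf{21} (2021).

\bibitem[Kap21]{Kap21} E.~Kaplan, \emph{Derivations on o-minimal fields}, Ph.D. thesis, University of Illinois Urbana-Champaign, 2021.

\bibitem[Kap22]{Kap22} E.~Kaplan, \emph{$T$-convex $T$-differential fields and their immediate extensions}, arXiv:2104.10802.

\bibitem[Kap23]{Kap23} E.~Kaplan, \emph{Liouville closed $H_T$-fields}, arXiv:2201.13258.

\bibitem[Kap24]{Kap24} E.~Kaplan, \emph{Constant power maps on Hardy fields and transseries}, arXiv:2412.17557.

\bibitem[Kap26]{Kap26} E.~Kaplan, \emph{Model completeness for the differential field of transseries with exponentiation}, arXiv:2004.14957, revised version of 2026.

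\bibitem[KPC]{KPC} E.~Kaplan and N.~Pynn-Coates, \emph{Monotone $T$-convex $T$-differential fields}, arXiv:2309.13951.

\bibitem[Tyn03]{Tyn03} J.~Tyne, \emph{$T$-levels and $T$-convexity}, Ph.D. thesis, University of Illinois Urbana-Champaign, 2003.

\end{thebibliography}

\end{document}
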